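\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1.08in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\CC}{\mathsf C}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dv}{div}

\title[Weak-type bounds near the Euclidean ball]
{Convex bodies within distance $1+\varepsilon$ of the ball have weak-type $(1,1)$ bound $O((1+n\varepsilon)\log^2 n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the centered maximal operator of a symmetric convex body in $\R^n$ at Banach--Mazur distance $1+\varepsilon$ from the Euclidean ball has weak-type $(1,1)$ norm $O((1+n\varepsilon)\log^2 n)$. Direct comparison with the ball loses a factor exponential in $n\varepsilon$. The exponent of $n\varepsilon$ is optimal: for every $\varepsilon\le1$ we construct such a body whose maximal operator has norm at least $(n\varepsilon)^{1-o(1)}$. In particular, the largest constant within distance $1+n^{-\theta}$ of the ball is $n^{1-\theta+o(1)}$ for every $0\le\theta\le1$. The upper bound comes from a truncated energy estimate for a damped wave equation, whose forcing term measures the difference between the radial and normal directions on the boundary of the body.
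\end{abstract}

\maketitle

\section{Introduction}

For an origin-symmetric convex body $K\subset\R^n$ and $f\in L^1_{\mathrm{loc}}(\R^n)$, let
\[
 A^K_rf(x):=\frac1{|rK|}\int_{rK}f(x-y)\,dy
 \qquad\text{and}\qquad
 \mathcal M_Kf:=\sup_{r>0}A_r^K|f|.
\]
Denote by $\CC(K)$ the norm of $\mathcal M_K$ from $L^1(\R^n)$ to $L^{1,\infty}(\R^n)$. It does not change under invertible linear transformations of $K$, and Vitali's lemma bounds it by $3^n$. Stein and Str\"omberg \cite{SS83} proved two much better estimates,
\begin{equation}\label{eq:SS}
 \CC(K)\lesssim n\log(1+n)\qquad\text{and}\qquad \CC(B_2^n)\lesssim n,
\end{equation}
where $B_2^n$ is the Euclidean ball. Constants implied by $\lesssim$ and $\approx$ are absolute unless we say otherwise.

The second estimate has recently been improved a great deal. Spector and Stockdale \cite{SS26} obtained $\CC(B^n_2)\lesssim\sqrt n\log(1+n)$ by partial balayage. Wang, Yu, Zhang, Zhang and Zhao \cite{WYZZZ} obtained a bound of order $\log\log n$, and showed that $\CC(B_2^n)$ is comparable to the weak-type norm of the heat maximal operator over times $1\le t\le 2$. Another version of their preprint states a dimension-free bound for the latter operator. Other bodies behave differently. Aldaz \cite{Aldaz} proved that the constants for cubes are unbounded, and after work of Aubrun \cite{Aubrun}, Iakovlev and Str\"omberg \cite{IS} showed that they are at least $cn^{1/4}$. This dependence on the shape is absent from the $L^p$ theory, where the bounds are uniform in $K$ for $p>3/2$ \cite{Bourgain,Carbery}, and uniform over unconditional bodies for every $p>1$ \cite{MNSW}.

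These results leave open which geometric feature of $K$ governs $\CC(K)$, and whether the good behavior of the ball survives a perturbation. Let $d(K)$ be the Banach--Mazur distance from $K$ to $B_2^n$, that is, the least $d$ such that $\mathcal E\subset K\subset d\mathcal E$ for some centered ellipsoid $\mathcal E$. Comparing kernels gives
\begin{equation}\label{eq:trivial}
 \CC(K)\le d(K)^n\,\CC(B_2^n).
\end{equation}
Whatever is known about the ball, this is weaker than \eqref{eq:SS} once $d(K)-1$ is much larger than $n^{-1}\log n$. Our main result replaces the exponential factor by a linear one.

\begin{theorem}\label{thm:upper}
For every $n\in\mathbb N$ and every symmetric convex body $K\subset\R^n$,
\[
 \CC(K)\lesssim\bigl(1+n(d(K)-1)\bigr)\log^2(1+n).
\]
\end{theorem}

No smoothness, product structure or further symmetry is assumed. The power of $n(d(K)-1)$ cannot be lowered at any distance between $1$ and $2$.

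\begin{theorem}\label{thm:lower}
For every $0<\gamma<1$ there is $c_\gamma>0$ with the following property. For every $n\in\mathbb N$ and $0<\varepsilon\le1$, there is a symmetric convex body $K\subset\R^n$ such that
\[
 d(K)\le1+\varepsilon\qquad\text{and}\qquad \CC(K)\ge c_\gamma(n\varepsilon)^{1-\gamma}.
\]
\end{theorem}

Together, the two theorems determine the growth exponent on the whole scale of distances: for each fixed $0\le\theta\le1$,
\[
 \sup\bigl\{\CC(K)\colon K\subset\R^n,\ d(K)\le1+n^{-\theta}\bigr\}=n^{1-\theta+o(1)}.
\]
They also locate the limit of any dimension-free theory. The constants of all bodies within distance $1+\varepsilon_n$ of the ball are $O(\CC(B_2^n))$ if $n\varepsilon_n$ is bounded, by \eqref{eq:trivial}, and their supremum tends to infinity whenever $n\varepsilon_n\to\infty$.

We deduce Theorem \ref{thm:upper} from an estimate in terms of a finer invariant. Write $p$ for the norm with unit ball $K$. By Euler's identity $x\cdot\nabla p=p$,
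\begin{equation}\label{eq:delta}
 \delta_0(K):=n\fint_K\Bigl|\frac{x}{p(x)}-\nabla p(x)\Bigr|^2dx=n(\alpha_1+\alpha_2-2),
 \qquad \alpha_1:=\fint_K\frac{|x|^2}{p^2},\quad\alpha_2:=\fint_K|\nabla p|^2.
\end{equation}
Thus $\delta_0(K)/n$ is the mean square difference between a point of $\partial K$ and the suitably normalized normal vector at that point. Let $\delta(K)$ be the infimum of $\delta_0$ over the invertible linear images of $K$. This quantity vanishes for ellipsoids, and it is a geometric analogue of the deficit in the Cram\'er--Rao inequality.

\begin{theorem}\label{thm:deficit}
For every symmetric convex body $K\subset\R^n$ and every $f\in L^1(\R^n)$,
\begin{equation}\label{eq:local}
 \Bigl\|\sup_{1\le r\le e}A_r^K|f|\Bigr\|_{L^{1,\infty}(\R^n)}\lesssim(1+\delta(K))\log(1+n)\,\|f\|_{L^1(\R^n)}.
\end{equation}
Consequently, $\CC(K)\lesssim(1+\delta(K))\log^2(1+n)$.
\end{theorem}

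Let us describe the proof. The arguments for the ball in \cite{SS83,SS26} begin by dominating its averages pointwise by the heat semigroup. For a nearby body this step is what produces the exponential factor in \eqref{eq:trivial}. We use instead an equation satisfied by the averages over $K$ themselves. Put $r=e^{s/n}$ and $D=(r/n)\nabla$. For $f\ge0$, smoothing at unit scale in $s$ produces a majorant $G(s,x)$ of $A_r^Kf(x)$ which solves
\begin{equation}\label{eq:wave-intro}
 \partial_s^2G+\partial_sG=D\cdot(DG-Y).
\end{equation}
With $Y=0$ this is the Euler--Poisson--Darboux equation for Euclidean ball averages. The shape of $K$ enters only through $Y$, and
\[
 \int_{\R^n}\frac{|Y|^2}{G}\,dx\lesssim\frac{1+\delta_0(K)}n\,\|f\|_1.
\]

Since $f$ is only integrable, we estimate the energy of $G$ with a weight that discards its large values. Such truncated estimates are standard for parabolic equations with $L^1$ data \cite{BG}. Equation \eqref{eq:wave-intro} is hyperbolic, but our solution is positive and $|\partial_s\log G|$ is small. This allows the second-order term to be absorbed after an integration by parts in $s$. The energy bound then yields half a derivative in $s$, up to an $L^1$ error, as in the variational theory of parabolic equations \cite{Lions}. Half a derivative just fails to control a supremum, and we lose one logarithm by summing over dyadic frequencies in logarithmic time. That summation is modeled on \cite[Section 5]{SS26}. The second logarithm comes from the localization theorem of Naor and Tao \cite{NT}.

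For Theorem \ref{thm:lower} we test on a periodic measure, following Aldaz \cite{Aldaz}. We perturb a Gaussian in about $n\varepsilon$ coordinates so that its periodization changes with the radius while the entropy of the periodization stays constant. A further perturbation, which preserves convexity, suppresses the fluctuations of the logarithmic density around this entropy for all radii at once. The averages at about $(n\varepsilon)^{1-\gamma}$ different radii are then concentrated on disjoint sets, and their heights lie in a common range that is short on the logarithmic scale.

We do not claim that the logarithms in Theorem \ref{thm:upper} are necessary. For the ball itself the theorem is weaker than the results of \cite{WYZZZ}, which we do not use, and it gives nothing new for the cube.

Section \ref{sec:energy} derives \eqref{eq:wave-intro} and the energy estimate. Section \ref{sec:trace} converts such an estimate into a bound for level sets. Section \ref{sec:body} constructs the bodies for the lower bound, and Section \ref{sec:main} contains the proofs of the three theorems.

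\section{A Damped Wave Equation and its Truncated Energy}\label{sec:energy}

In this section $n\ge400$, the function $f\in C_c^\infty(\R^n)$ is nonnegative, and $\delta_0=\delta_0(K)$. We keep the notation $r=e^{s/n}$ and $D=(r/n)\nabla$.

\subsection{The kernels}
For a function $\psi$ on $\R$ and $s\in\R$, define
\[
 k_s^\psi(x):=\frac{\psi(\rho)}{|K|\,p(x)^n},\qquad\text{where }\rho=n\log p(x)-s.
\]
If $h$ is bounded and homogeneous of degree zero, integration in polar coordinates gives
\begin{equation}\label{eq:polar}
 \int_{\R^n}k_s^\psi\,h\,dx=\int_\R\psi\,d\rho\ \fint_Kh\,dx.
\end{equation}
We use two profiles,
\[
 \psi_0(\rho):=\sech(\rho/100)\qquad\text{and}\qquad\psi_1:=\psi_0-\psi_0'.
\]
Since $|\sech'|,|\sech''|\le\sech$ and $|\sech'''|\le5\sech$, both of them satisfy
\begin{equation}\label{eq:profile}
 \psi(\rho)\approx e^{-|\rho|/100}\qquad\text{and}\qquad|\psi'|,|\psi''|\le\frac{\psi}{50}.
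\end{equation}
Each higher derivative of $\psi$ is also bounded by a multiple of $\psi$. The kernel of $A_r^K$ corresponds to the profile $e^\rho\mathbf 1_{\{\rho\le0\}}$, which is at most $\psi_0\le2\psi_1$. Hence
\begin{equation}\label{eq:dominate}
 A_r^Kf\le k_s^{\psi_0}*f\le2\,k_s^{\psi_1}*f.
\end{equation}

\begin{lemma}\label{lem:equation}
Let $\psi\in\{\psi_0,\psi_1\}$, and set $G(s,\cdot)=k_s^\psi*f$ and $H=G+\partial_sG$. Then $H(s,\cdot)=k_s^{\psi-\psi'}*f$,
\begin{equation}\label{eq:compare}
 \tfrac{49}{50}G\le H\le\tfrac{51}{50}G,\qquad|\partial_sH|\le\tfrac2{49}H,\qquad\int_{\R^n}H\,dx\lesssim\|f\|_1.
\end{equation}
Moreover, there are a vector field $Y$ and a function $W\ge0$ such that
\begin{equation}\label{eq:wave}
 \partial_sH=D\cdot(DG-Y)
\end{equation}
and, for every $s$,
\begin{equation}\label{eq:forcing}
 |Y|^2+|\partial_sY|^2\lesssim GW,\qquad\int_{\R^n}W\,dx\lesssim\frac{1+\delta_0}n\,\|f\|_1.
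\end{equation}
\end{lemma}

\begin{proof}
Put $\chi=\psi-\psi'$. As $\partial_sk^\psi_s=-k_s^{\psi'}$, we have $H=k_s^\chi*f$, and \eqref{eq:compare} follows from \eqref{eq:polar} and \eqref{eq:profile}.

The kernels are locally Lipschitz away from the origin. Differentiation and Euler's identity give, almost everywhere,
\begin{equation}\label{eq:kernel-identities}
 Dk_s^\psi=-\frac{r\nabla p}{p}\,k_s^\chi
 \qquad\text{and}\qquad
 \partial_sk_s^\chi=-\frac1n\dv(xk_s^\chi)=-D\cdot\Bigl(\frac xr\,k_s^\chi\Bigr).
\end{equation}
We have $p/r=e^{\rho/n}$, and $e^{2|\rho|/n}\psi$ is integrable because $n\ge400$. Thus $k_s^\psi$, $xk_s^\chi$ and their first derivatives are integrable. Since a point is removable for $W^{1,1}(\R^n)$, the identities \eqref{eq:kernel-identities} hold in the sense of distributions. They give \eqref{eq:wave} with
\[
 Y:=(\beta_sk_s^\chi)*f,\qquad\beta_s(x):=\frac xr-\frac{r\nabla p(x)}{p(x)}.
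\]
Using Euler's identity again,
\[
 |\beta_s|^2=e^{2\rho/n}\frac{|x|^2}{p^2}+e^{-2\rho/n}|\nabla p|^2-2
 \qquad\text{and}\qquad
 |\partial_s\beta_s|^2=\frac{|\beta_s|^2+4}{n^2}.
\]
Therefore $|Y|+|\partial_sY|\lesssim\bigl((|\beta_s|+n^{-1})k_s^\psi\bigr)*f$. By the Cauchy--Schwarz inequality, the first part of \eqref{eq:forcing} holds with
\[
 W:=\bigl((|\beta_s|^2+n^{-2})k_s^\psi\bigr)*f.
\]
Finally, $\int|e^{\pm2\rho/n}-1|\psi\,d\rho\lesssim1/n$ by \eqref{eq:profile}, so \eqref{eq:polar} and \eqref{eq:delta} give
\[
 \int_{\R^n}|\beta_s|^2k_s^\psi\,dx
 =\int_\R\bigl(\alpha_1e^{2\rho/n}+\alpha_2e^{-2\rho/n}-2\bigr)\psi\,d\rho
 \lesssim(\alpha_1+\alpha_2-2)+\frac{\alpha_1+\alpha_2}n\lesssim\frac{1+\delta_0}n.
\]
This proves the second part of \eqref{eq:forcing}.
\end{proof}

\subsection{The energy estimate}
Define
\[
 \Phi(t):=\frac t{1+t},\qquad\omega(t):=-\Phi''(t)=\frac2{(1+t)^3},\qquad\zeta(s):=\sech(s/n).
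\]
Note that $|\zeta'|\le\zeta/n$ and $\int\zeta=\pi n$. Double integrals are over $\R\times\R^n$ unless indicated otherwise.

\begin{proposition}\label{prop:energy}
For $\psi\in\{\psi_0,\psi_1\}$ and $G=k_s^\psi*f$,
\[
 \iint\zeta\,\frac{|DG|^2}{(1+G)^3}\,dx\,ds\lesssim(1+\delta_0)\|f\|_1.
\]
\end{proposition}

\begin{proof}
Let $P=DG$ and $\mathcal I=\iint\zeta\,\omega(H)|P|^2$. Since $H\approx G$, it suffices to bound $\mathcal I$. By \eqref{eq:forcing} and the inequality $\omega(H)G\lesssim1$,
\begin{equation}\label{eq:Y-energy}
 \iint\zeta\,\omega(H)\bigl(|Y|^2+|\partial_sY|^2\bigr)\lesssim(1+\delta_0)\|f\|_1.
\end{equation}
Likewise, \eqref{eq:kernel-identities} and Cauchy--Schwarz give
\[
 \omega(H)\bigl(|P|^2+|\partial_sP|^2\bigr)\lesssim\bigl(e^{-2\rho/n}|\nabla p|^2k_s^\psi\bigr)*f,
\]
and the integral of the right side in $x$ is finite and independent of $s$. Thus $\mathcal I<\infty$, and the integrations by parts in $s$ below have no boundary terms. Those in $x$ are legitimate because $G$, $H$ and $Y$ are convolutions of integrable kernels with $f\in C_c^\infty$.

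By \eqref{eq:wave},
\begin{equation}\label{eq:renormalized}
 \partial_s\Phi(H)=D\cdot\bigl(\Phi'(H)(P-Y)\bigr)+\omega(H)\,DH\cdot(P-Y).
\end{equation}
Since $\partial_sr=r/n$, we have $DH=(1-\frac1n)P+\partial_sP$. Multiplying \eqref{eq:renormalized} by $\zeta$ and integrating, we obtain
\begin{equation}\label{eq:tested}
 \iint\zeta\,\omega(H)\Bigl[\Bigl(1-\frac1n\Bigr)P+\partial_sP\Bigr]\cdot(P-Y)=-\iint\zeta'\,\Phi(H)\lesssim\|f\|_1.
\end{equation}
The weight varies slowly in $s$. Indeed, by \eqref{eq:compare},
\[
 |\partial_s(\zeta\,\omega(H))|\le\Bigl(\frac1n+\frac{3|\partial_sH|}{1+H}\Bigr)\zeta\,\omega(H)\le\frac14\,\zeta\,\omega(H).
\]
Consequently,
\[
 \Bigl|\iint\zeta\,\omega(H)\,\partial_sP\cdot P\Bigr|=\frac12\Bigl|\iint\partial_s(\zeta\,\omega(H))\,|P|^2\Bigr|\le\frac{\mathcal I}8
\]
and
\[
 \Bigl|\iint\zeta\,\omega(H)\,\partial_sP\cdot Y\Bigr|=\Bigl|\iint P\cdot\partial_s(\zeta\,\omega(H)Y)\Bigr|
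 \le\iint\zeta\,\omega(H)\,|P|\bigl(|Y|+|\partial_sY|\bigr).
\]
Inserting these bounds in \eqref{eq:tested} and using Cauchy--Schwarz with \eqref{eq:Y-energy}, we get
\[
 \tfrac34\,\mathcal I\lesssim\|f\|_1+\mathcal I^{1/2}\bigl((1+\delta_0)\|f\|_1\bigr)^{1/2}.
\]
As $\mathcal I$ is finite, the proposition follows.
\end{proof}

\begin{corollary}\label{cor:parabolic}
There are a function $w\colon\R\times\R^n\to[0,1]$, a vector field $V$ and a function $g$ such that $|\partial_sw|\le1$,
\[
 \partial_sw=n^{-1}\dv V+g,\qquad
 \|n^{-1}\nabla w\|_2^2+\|V\|_2^2+\|g\|_1+n^{-1}\|w\|_1\lesssim(1+\delta_0)\|f\|_1,
\]
and
\[
 \Bigl\{x\colon\sup_{1\le r\le e}A_r^Kf(x)>2\Bigr\}\subset\Bigl\{x\colon\sup_sw(s,x)>\tfrac12\Bigr\}.
\]
The norms of $w$, $\nabla w$, $V$ and $g$ are taken on $\R\times\R^n$.
\end{corollary}

\begin{proof}
Let $G,H,Y$ correspond to $\psi=\psi_0$, so that $H=k_s^{\psi_1}*f$. Proposition \ref{prop:energy}, applied once with $\psi_0$ and once with $\psi_1$, and \eqref{eq:Y-energy} give
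\begin{equation}\label{eq:three}
 \int_{|s|\le3n}\int_{\R^n}\omega(H)\bigl(|DG|^2+|DH|^2+|Y|^2\bigr)\,dx\,ds\lesssim(1+\delta_0)\|f\|_1.
\end{equation}
Choose a smooth function $\tau(s)$ with values in $[0,1]$, equal to $1$ on $[0,n]$, supported in $[-3n,3n]$, and with $|\tau'|\le1/n$. Set
\[
 w=\tau\,\Phi(H),\qquad V=\tau r\,\Phi'(H)(DG-Y),\qquad g=\tau\,\omega(H)\,DH\cdot(DG-Y)+\tau'\,\Phi(H).
\]
The equation for $w$ follows from \eqref{eq:renormalized}. The norm bounds follow from \eqref{eq:three} and \eqref{eq:compare}, since $(\Phi')^2\le\omega$, $\Phi(H)\le H$, and $r\approx1$ on the support of $\tau$. Also $|\partial_sw|\le\frac1n+\frac2{49}\le1$. The inclusion follows from \eqref{eq:dominate}.
\end{proof}

\section{A Level Set Estimate by Dyadic Frequencies in Time}\label{sec:trace}

The next lemma does not involve $K$, and its constant does not depend on the dimension.

\begin{lemma}\label{lem:trace}
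Let $\lambda>0$ and $N\ge2$. Suppose that $w\colon\R\times\R^n\to[0,1]$ is smooth, $|\partial_sw|\le1$,
\[
 \partial_sw=\lambda\dv V+g,\qquad\text{and}\qquad\|\lambda\nabla w\|_2^2+\|V\|_2^2+\|g\|_1+N^{-1}\|w\|_1\le E.
\]
Then $|\{x\colon\sup_sw(s,x)>1/2\}|\lesssim E\log N$.
\end{lemma}

\begin{proof}
Fix a Schwartz function $\varphi$ on $\R$ whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Let $S_j$ denote convolution in $s$ with $2^{-j}\varphi(2^{-j}\,\cdot)$, and put $Q_j=S_j-S_{j+1}$. The function $\varphi-\frac12\varphi(\cdot/2)$ has a Schwartz primitive $\widetilde\varphi$. If $\widetilde Q_j$ is convolution with $2^{-j}\widetilde\varphi(2^{-j}\,\cdot)$, then $Q_j=2^j\widetilde Q_j\partial_s$. The multipliers of $Q_j$ and $\widetilde Q_j$ are uniformly bounded and supported where $2^{-j-1}\le|\xi|\le2^{-j+1}$.

Since $|\partial_sw|\le1$, there is an absolute integer $j_0\le0$ with $|w-S_{j_0}w|\le1/8$. For $j_1=\lceil\log_2N\rceil$,
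\begin{equation}\label{eq:lowest}
 \Bigl\|\sup_s|S_{j_1}w|\Bigr\|_{L^1(\R^n)}\lesssim2^{-j_1}\|w\|_1\le E.
\end{equation}
It remains to treat $Q_jw$ for the $O(\log N)$ indices $j_0\le j<j_1$. Let $T_j=\exp(2^j\lambda^2\Delta)$, acting in $x$. The equation for $w$ gives $Q_jw=a_j+b_j$, where
\[
 a_j=(I-T_j)Q_jw+2^jT_j\lambda\dv\widetilde Q_jV
 \qquad\text{and}\qquad
 b_j=2^jT_j\widetilde Q_jg.
\]
As $T_j$ is a positive contraction of $L^1(\R^n)$,
\begin{equation}\label{eq:b}
 \Bigl\|\sum_j\sup_s|b_j|\Bigr\|_{L^1(\R^n)}\le(j_1-j_0)\|\widetilde\varphi\|_\infty\|g\|_1\lesssim E\log N.
\end{equation}
Plancherel's theorem in $x$, with the inequalities $1-e^{-t^2}\le|t|$ and $|t|e^{-t^2}\le1$, gives
\[
 \|a_j\|_2\le2^{j/2}\bigl(\|Q_j\lambda\nabla w\|_2+\|\widetilde Q_jV\|_2\bigr).
\]
For almost every $x$, the function $a_j(\cdot,x)$ has frequencies $|\xi|\le2^{-j+1}$, so that $\sup_s|a_j|^2\lesssim2^{-j}\int|a_j|^2\,ds$. By Cauchy--Schwarz in $j$ and Plancherel's theorem in $s$,
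\begin{equation}\label{eq:a}
 \Bigl\|\sum_j\sup_s|a_j|\Bigr\|_{L^2(\R^n)}^2
 \lesssim\log N\sum_j\bigl(\|Q_j\lambda\nabla w\|_2^2+\|\widetilde Q_jV\|_2^2\bigr)\lesssim E\log N.
\end{equation}
If $\sup_sw(s,x)>1/2$, then one of the three functions estimated in \eqref{eq:lowest}, \eqref{eq:b} and \eqref{eq:a} exceeds $1/8$ at $x$. Chebyshev's inequality finishes the proof.
\end{proof}

\section{Nearly Euclidean Bodies with Rigid Periodizations}\label{sec:body}

\subsection{A small ball estimate}
We need to force many sums of independent variables to be close to their means simultaneously. The following crude bound requires no lower bound on the covariance.

\begin{lemma}\label{lem:small-ball}
Let $X_1,\dots,X_m$, $m\ge3$, be independent and identically distributed random vectors in $\R^J$ with mean zero and $|X_i|\le1$. If $\ell\ge\max\{100,J\log m\}$, then
\[
 \mathbb P\bigl(|X_1+\dots+X_m|\le\ell^3\bigr)\ge e^{-\ell}.
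\]
\end{lemma}

\begin{proof}
Let $S=\sum X_i$, let $\phi$ be the characteristic function of $X_1$, and let $\Theta$ be a centered Gaussian vector with covariance $\ell^{-4}I$. Then
\[
 Z:=\E\,e^{-|S|^2/(2\ell^4)}=\E\,\phi(\Theta)^m.
\]
Put $q(\theta)=\E\langle X_1,\theta\rangle^2\le|\theta|^2$. Taylor's formula gives $|\phi-1|\le q/2$ and $|\phi-1+q/2|\le|\theta|q/6$. Hence $|\log\phi+q/2|\le|\theta|q/2$ for $|\theta|\le1/2$. With $\sigma=1/(2J)$, it follows that
\[
 |\phi^m-e^{-mq/2}|\le e^{-(1-\sigma)mq/2}-e^{-mq/2}\qquad\text{for }|\theta|\le\sigma.
\]
Diagonalizing $q$, we have $z(t):=\E\,e^{-tmq(\Theta)/2}=\prod_{j\le J}(1+t\lambda_j)^{-1/2}$ with $0\le\lambda_j\le m\ell^{-4}$. Thus
\[
 z(1)\ge m^{-J/2}\ge e^{-\ell/2}\qquad\text{and}\qquad z(1-\sigma)\le(1-\sigma)^{-J/2}z(1)\le\sqrt2\,z(1).
\]
Since $J\le\ell$, we also have $\mathbb P(|\Theta|>\sigma)\le2^{J/2}e^{-\ell^4\sigma^2/4}\le e^{\ell-\ell^2/16}\le e^{-5\ell}$. Therefore
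\[
 Z\ge(2-\sqrt2)z(1)-2e^{-5\ell}\ge\tfrac12e^{-\ell/2},
\]
and $\mathbb P(|S|\le\ell^3)\ge Z-e^{-\ell^2/2}\ge e^{-\ell}$.
\end{proof}

\subsection{Periodizations of constant entropy}
For the rest of this section, fix $0<\gamma<1$, let $m$ be an integer that is sufficiently large in terms of $\gamma$, and put
\[
 \Lambda=m^{\gamma/34},\qquad a=\Lambda^{-4},\qquad R=3\Lambda^{15}.
\]
Implicit constants may now depend on $\gamma$. Tori $\mathbb T^j=(\R/2\pi\mathbb Z)^j$ carry their Haar probability measure.

The function
\[
 I(t):=\int_{\mathbb T}(1+t\cos y)\log(1+t\cos y)\,dy=\frac{t^2}4+O(t^4)
\]
is even and analytic near $0$. So there is an odd analytic function $\iota$ near $0$ with $\iota'(0)=1$ and $I(\iota(t))=t^2/4$. Define $t_1(r)=\iota(a\cos r)$ and $t_2(r)=\iota(a\sin r)$. For $r,r'\in[1,3/2]$,
\begin{equation}\label{eq:circle}
 I(t_1(r))+I(t_2(r))=\frac{a^2}4\qquad\text{and}\qquad|t_1(r)-t_1(r')|\ge\frac a2\,|r-r'|.
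\end{equation}

\begin{lemma}\label{lem:densities}
For $j=1,2$ there is an even smooth function $U_j$ supported in $[-2,2]$, with $|U_j|+|U_j''|\lesssim\Lambda^{-1}$, such that the probability density $\nu_j(v)\propto e^{-v^2/2-U_j(v)}$ has the following property. For every $r\in[1,3/2]$, the image of $\nu_j$ under $v\mapsto\Lambda rv\in\mathbb T$ has density
\begin{equation}\label{eq:periodization}
 1+t_j(r)\cos y+O(m^{-2}).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\vartheta\in C_c^\infty((1/2,2))$ equal to $1$ on $[1,3/2]$, and an even $\vartheta_0\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$. Define a real even function $h_j$ by
\[
 \int_\R h_j(v)e^{-iv\xi}\,dv=\tfrac12\vartheta(|\xi|)\,t_j(|\xi|).
\]
The functions $h_j/a$ are bounded in the Schwartz space, uniformly in $m$. Let $\mathsf g$ be the standard Gaussian density, and define $U_j$ by
\[
 \mathsf g(v)e^{-U_j(v)}=\mathsf g(v)+\vartheta_0(v)\,\Lambda h_j(\Lambda v).
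\]
The last term is supported in $[-2,2]$, and its derivatives of order at most two are $O(a\Lambda^3)=O(\Lambda^{-1})$. This gives the bounds on $U_j$.

By Poisson summation, the image of $\Lambda h_j(\Lambda v)\,dv$ under $v\mapsto\Lambda rv$ has density exactly $t_j(r)\cos y$, and the image of $\mathsf g$ has density $1+O(e^{-\Lambda^2/2})$. Inserting the cutoff $\vartheta_0$ changes the former by at most a constant times
\[
 \sum_{l\in\mathbb Z\colon|y+2\pi l|\ge\Lambda r}\Bigl|h_j\Bigl(\frac{y+2\pi l}r\Bigr)\Bigr|,
\]
which is $O(\Lambda^{-M})$ for every fixed $M$. So $\mathsf ge^{-U_j}$ satisfies \eqref{eq:periodization}. In particular its mass is $1+O(m^{-2})$, and normalizing it preserves \eqref{eq:periodization}.
\end{proof}

Write points of $\R^{2m}$ and $\mathbb T^{2m}$ as $u=(u_i',u_i'')_{i\le m}$ and $y=(y_i',y_i'')_{i\le m}$, and let $\nu=(\nu_1\otimes\nu_2)^{\otimes m}$. On $\mathbb T^{2m}$ define the probability density
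\[
 \Pi_r(y):=\prod_{i=1}^m(1+t_1(r)\cos y_i')(1+t_2(r)\cos y_i'')
\]
and the two statistics
\[
 L_r^1(y):=\log\Pi_r(y)-\frac{ma^2}4,\qquad L_r^2(y):=\sum_{i=1}^m\cos y_i'-\frac{m\,t_1(r)}2.
\]
The first will control the height of the averages, and the second their location. For $u\in\R^{2m}$, set
\[
 T(u):=\max_{j=1,2}\ \sup_{1\le r\le3/2}|L_r^j(\Lambda ru)|.
\]

\begin{lemma}\label{lem:good-set}
The set $\mathcal G=\{u\colon|u|_\infty\le\Lambda,\ T(u)\le\Lambda^{15}\}$ satisfies $\nu(\mathcal G)\ge\frac12e^{-\Lambda^4}$.
\end{lemma}

\begin{proof}
Condition $\nu$ on the event $|u|_\infty\le\Lambda$, which has probability at least $1/2$. The pairs $(u_i',u_i'')$ remain independent and identically distributed, and the law of each changes by $O(m^{-2})$ in total variation. For fixed $r$ and $j$, the quantity $L^j_r(\Lambda ru)$ is a sum of $m$ bounded terms, one for each pair. Its mean is $O(m^{-1})$ by \eqref{eq:circle} and \eqref{eq:periodization}.

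Let $\mathcal N$ consist of $\lceil\Lambda^3\rceil+1$ equally spaced points of $[1,3/2]$, including the endpoints. Collect the centered summands for $r\in\mathcal N$ and $j=1,2$ into vectors of dimension $J=2|\mathcal N|$. These vectors have length $O(\sqrt J)\le\Lambda^2$. Lemma \ref{lem:small-ball} with $\ell=\Lambda^4$ shows that, with conditional probability at least $e^{-\Lambda^4}$,
\begin{equation}\label{eq:net}
 |L_r^j(\Lambda ru)|\le\Lambda^{14}+1\qquad\text{for all }r\in\mathcal N,\ j=1,2.
\end{equation}
Fix an integer $M\ge34/\gamma$. For $|u|_\infty\le\Lambda$, the $M$th derivative of $r\mapsto L_r^j(\Lambda ru)$ is $O(m\Lambda^{2M})$. Lagrange interpolation at $M$ consecutive points of $\mathcal N$ therefore shows that \eqref{eq:net} implies
\[
 T(u)\lesssim\Lambda^{14}+m\Lambda^{2M}\Lambda^{-3M}\lesssim\Lambda^{14}.
\]
For large $m$, this gives $T(u)\le\Lambda^{15}$.
\end{proof}

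\subsection{The body}

\begin{proposition}\label{prop:body}
If $n\ge10m$, there is a symmetric convex body $K\subset\R^n$ with $d(K)\le1+2m/n$ such that the marginal density $\mu$ of the uniform probability measure on $K$ in the first $2m$ coordinates satisfies
\begin{equation}\label{eq:marginal}
 \mu\le e^R\nu\qquad\text{and}\qquad\mu(\{T\le R\})\ge\tfrac12.
\end{equation}
\end{proposition}

\begin{proof}
Define the even functions
\[
 \eta(u):=\sum_{i=1}^m\bigl(U_1(u_i')+U_2(u_i'')\bigr)+\Lambda^{-3}T(u),\qquad\Psi(u):=\frac{|u|^2}2+\eta(u).
\]
Then $|\eta|\le m/2$, because $T\lesssim m$ and $|U_j|\lesssim\Lambda^{-1}$. Each of the functions $u\mapsto\pm L_r^j(\Lambda ru)$ has a diagonal Hessian with entries $O(\Lambda^2)$. Hence $\Psi$ is a supremum of functions with Hessian at least $(1-O(\Lambda^{-1}))I$, and so it is convex. Note that $e^{-\Psi}$ is a constant multiple of $e^{-\Lambda^{-3}T}\nu$.

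On $\mathcal G$ the function $\Psi$ takes values in $[-m,2m\Lambda^2]$. By the pigeonhole principle, there is $\Psi_0\ge-m$ such that $\mathcal G_0=\mathcal G\cap\{|\Psi-\Psi_0|\le1\}$ has $\nu(\mathcal G_0)\ge\nu(\mathcal G)/(3m\Lambda^2)$. Let $n'=n-2m$ and $b=\Psi_0+n'/2$, and define
\[
 K:=\Bigl\{(u,z)\in\R^{2m}\times\R^{n'}\colon\Psi(u)+\frac{|z|^2}2\le b\Bigr\}.
\]
This symmetric convex set lies between the Euclidean balls of radii $\sqrt{2b-m}$ and $\sqrt{2b+m}$. Since $2b-m\ge n-5m\ge n/2$,
\[
 d(K)\le\Bigl(1+\frac{2m}{2b-m}\Bigr)^{1/2}\le1+\frac{2m}n.
\]
The marginal $\mu$ is proportional to $\bigl(1-2(\Psi-\Psi_0)/n'\bigr)_+^{n'/2}$. This function is at most $e^{\Psi_0-\Psi}$ everywhere, and at least $\frac12e^{\Psi_0-\Psi}$ on $\mathcal G_0$. By Lemma \ref{lem:good-set},
\[
 \mu\le\frac{2e^{-\Lambda^{-3}T}\,\nu}{\int_{\mathcal G_0}e^{-\Lambda^{-3}T}\,d\nu}
 \le12m\Lambda^2e^{\Lambda^4+\Lambda^{12}}e^{-\Lambda^{-3}T}\,\nu
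 \le\exp\bigl(2\Lambda^{12}-\Lambda^{-3}T\bigr)\,\nu.
\]
Thus $\mu\le e^R\nu$, and $\mu(\{T>R\})\le e^{-\Lambda^{12}}\le1/2$.
\end{proof}

\section{Proofs of the Main Results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:deficit}]
Vitali's lemma covers $n<400$, so let $n\ge400$. For nonnegative $f\in C_c^\infty(\R^n)$, Corollary \ref{cor:parabolic} and Lemma \ref{lem:trace}, with $\lambda=1/n$ and $N=n$, give
\[
 \Bigl|\Bigl\{\sup_{1\le r\le e}A_r^Kf>2\Bigr\}\Bigr|\lesssim(1+\delta_0(K))\log n\,\|f\|_1.
\]
Other levels follow by homogeneity. The estimate extends to all of $L^1$ by density, since the local maximal operator is bounded on $L^1$ with norm at most $e^n$. Its weak-type norm is the same for all linear images of $K$, so $\delta_0(K)$ may be replaced by $\delta(K)$. This proves \eqref{eq:local}.

For the second assertion we use the following case of the localization theorem of Naor and Tao \cite[Theorem 1.1]{NT}. Suppose that in a metric measure space, multiplying the radius of any ball by $1+1/n$ multiplies its measure by at most $5$. If $M_{\mathcal R}$ denotes the centered maximal operator with radii in $\mathcal R$, then
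\[
 \|M_{(0,\infty)}\|_{L^1\to L^{1,\infty}}\lesssim1+\sup_{t>0}\|M_{[t,nt]}\|_{L^1\to L^{1,\infty}}.
\]
The hypothesis holds for every norm on $\R^n$ with Lebesgue measure. An interval $[t,nt]$ is covered by $\lceil\log n\rceil$ intervals of the form $[t',et']$, and \eqref{eq:local} applies to each of them by scaling. Adding the measures of the corresponding level sets gives $\CC(K)\lesssim(1+\delta(K))\log^2n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $d=d(K)$. After a linear transformation, $d^{-1/2}|x|\le p(x)\le d^{1/2}|x|$. The first inequality gives $\alpha_1\le d$. The second, together with the triangle inequality, shows that $p$ is $d^{1/2}$-Lipschitz, so $\alpha_2\le d$. By \eqref{eq:delta}, $\delta(K)\le2n(d-1)$, and Theorem \ref{thm:deficit} applies.
\end{proof}

\begin{remark}
The invariant $\delta$ can be much smaller than $n(d-1)$. For the unit ball $B_q^n$ of $\ell_q^n$ with $1\le q\le3$, integration against $e^{-p(x)^q}$ gives
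\[
 \fint_{B^n_q}\frac{|x_1|^t}{p(x)^t}\,dx=\frac{\Gamma((1+t)/q)\,\Gamma(n/q)}{\Gamma(1/q)\,\Gamma((n+t)/q)}.
\]
Taking $t=2$ and $t=2q-2$, we find $\alpha_1\alpha_2=\kappa(q)+O(1/n)$, where $\kappa(q)=q^2\Gamma(3/q)\Gamma(2-1/q)/\Gamma(1/q)^2$. Euler's identity and Cauchy--Schwarz give $\alpha_1\alpha_2\ge1$, so the smooth function $\kappa$ attains its minimum $1$ at $q=2$. Optimizing over dilates of the body,
\[
 \delta(B_q^n)\le2n\bigl(\sqrt{\alpha_1\alpha_2}-1\bigr)\lesssim1+n(q-2)^2.
\]
Thus $\CC(B_q^n)\lesssim\log^2n$ for $|q-2|\le n^{-1/2}$, although $n(d(B^n_q)-1)\approx\sqrt n\log n$ at the ends of this range.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Since $\CC(B_2^n)\ge1$, we may assume that $n\varepsilon$ is large in terms of $\gamma$. Let $m=\lfloor n\varepsilon/10\rfloor$, and take $K$ and $\mu$ from Proposition \ref{prop:body}. Then $d(K)\le1+\varepsilon$.

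For $r\in[1,3/2]$, let $F_r$ be the density of the image of $\mu$ under $u\mapsto\Lambda ru\in\mathbb T^{2m}$. If $\varphi\ge0$ is continuous on $\mathbb T^{2m}$ and $f(u,z)=\varphi(\Lambda u)$, then $A_r^Kf(u,z)=(F_r*\varphi)(\Lambda u)$. Apply the weak-type inequality to the restriction of $f$ to a large cube, divide by the volume of the cube, and let its side tend to infinity. Then let $\varphi$ run through an approximate identity. For every finite set $\mathcal R\subset[1,3/2]$, we obtain
\begin{equation}\label{eq:torus}
 \Bigl|\Bigl\{y\in\mathbb T^{2m}\colon\max_{r\in\mathcal R}F_r(y)>\alpha\Bigr\}\Bigr|\le\frac{\CC(K)}\alpha\qquad\text{for all }\alpha>0.
\end{equation}

Let $E_r=\{|L_r^1|\le R\}\cap\{|L_r^2|\le R\}$ and $\alpha_*=e^{ma^2/4}$. If $T(u)\le R$, then $\Lambda ru\in E_r$. By \eqref{eq:marginal} and \eqref{eq:periodization}, we also have $F_r\le2e^R\Pi_r$. Since $\int\Pi_r=1$ and $e^{-R}\alpha_*\le\Pi_r\le e^R\alpha_*$ on $E_r$, it follows that
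\begin{equation}\label{eq:shell}
 \int_{E_r}F_r\ge\frac12,\qquad|E_r|\le\frac{e^R}{\alpha_*},\qquad F_r\le2e^{2R}\alpha_*\ \text{ on }E_r.
\end{equation}
By \eqref{eq:circle}, $|L_r^2-L_{r'}^2|\ge ma|r-r'|/4$ everywhere. Hence $E_r$ and $E_{r'}$ are disjoint when $|r-r'|\ge9R/(ma)$. Choose $\mathcal R\subset[1,3/2]$ with this spacing and with $|\mathcal R|\ge ma/(18R)$, and put
\[
 F=\sum_{r\in\mathcal R}F_r\mathbf 1_{E_r},\qquad\alpha_-=\tfrac14e^{-R}\alpha_*,\qquad\alpha_+=2e^{2R}\alpha_*.
\]
Then $F\le\max_{r\in\mathcal R}F_r$ and $F\le\alpha_+$. By \eqref{eq:shell}, the part of $E_r$ where $F_r\le\alpha_-$ contributes at most $1/4$ to $\int_{E_r}F_r$. Therefore \eqref{eq:torus} gives
\[
 \frac{|\mathcal R|}4\le\int_{\{F>\alpha_-\}}F
 =\alpha_-|\{F>\alpha_-\}|+\int_{\alpha_-}^{\alpha_+}|\{F>\alpha\}|\,d\alpha
 \le\CC(K)\,(1+\log8+3R).
\]
We conclude that $\CC(K)\gtrsim ma/R^2\gtrsim m\Lambda^{-34}=m^{1-\gamma}\gtrsim(n\varepsilon)^{1-\gamma}$.
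\end{proof}

\section*{Artificial Intelligence Statement}
This paper, including its proofs, was produced by an AI system. It has not been checked by a human referee.

\end{document}
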